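\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newenvironment{parts}{\begin{itemize}}{\end{itemize}}
\newcommand{\Part}[1]{\item[\upshape#1]}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kbar}{{\bar k}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
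\newcommand{\gq}{\mathfrak{q}}
\newcommand{\e}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Irrationality Bounds in Positive Characteristic]
{A Uniform Irrationality Bound for Separably Rationally Connected
Varieties in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective separably rationally connected variety of
dimension~$n$ over an arbitrary field~$k$ of positive characteristic. We
prove that $X$ has a dominant rational map to~$\PP^n$ over~$k$, and hence
a closed point, whose degree is at most a constant depending only on~$n$.
\end{abstract}

\maketitle
\tableofcontents

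\section{Introduction}
\label{section:intro}

A conic need not have a rational point, but it always has a point of
degree at most~$2$ and a map of degree~$2$ to the line. For curves of
genus one, neither degree can be bounded. It is natural to ask whether the
higher dimensional analogues of conics, the rationally connected
varieties, behave like conics in this respect. From dimension two onward
they form infinitely many families, so there is no obvious reason for a
bound to exist.

In characteristic zero a bound can be deduced from the minimal model
program and the boundedness of Fano varieties. In positive characteristic
neither of these is available in general, and neither is resolution of
singularities. The purpose of this paper is to prove the bound in positive
characteristic, in every dimension and over every field.

We use the following notation.
\begin{itemize}
\item[$k$] a field of characteristic $p>0$, not necessarily perfect.
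\item[$\kbar$] an algebraic closure of $k$.
\item[$X$] a variety over $k$, i.e., a geometrically integral
  quasi-projective $k$-scheme.
\item[$n$] the dimension of $X$, which we assume to be positive.
\item[$K_X$] the canonical bundle of $X$, when $X$ is smooth.
\end{itemize}

\begin{definition}
The \emph{degree of irrationality} $\irr_k(X)$ is the least degree of a
dominant rational map $X\dashrightarrow\PP^n$ defined over~$k$.
Inseparable maps are allowed, and are counted with their full degree.
\end{definition}

\begin{definition}
Let $X$ be smooth. A non-constant morphism $\gamma:\PP^1_\kbar\to X_\kbar$
is a \emph{free curve} if $\gamma^*T_X$ is globally generated, and a
\emph{very free curve} if $\gamma^*T_X$ is ample. A smooth projective
variety is \emph{separably rationally connected} if it has a very free
curve.
\end{definition}

For example, a smooth projective variety that becomes rational, or
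separably unirational, over~$\kbar$ is separably rationally
connected~\cite[IV.3]{Kollar}. Here is our main result in the projective
case. Theorem~\ref{theorem:general} removes the projectivity assumption
and also treats varieties that merely have a free curve.

\begin{theorem}
\label{theorem:main}
For every $n\ge1$ there is a constant $C(n)$ with the following property.
If $k$ is a field of positive characteristic and $X/k$ is a smooth
projective separably rationally connected variety of dimension~$n$, then
\[
  \irr_k(X)\le C(n).
\]
\end{theorem}

The constant does not depend on~$p$. Separability is essential, and so is
smoothness when $k$ is imperfect; see Section~\ref{section:examples}.

The study of $\irr_k$ over non-closed fields was proposed by Bastianelli,
De~Poi, Ein, Lazarsfeld, and Ullery~\cite[Problem~4.8]{BDELU}. Its values
on del Pezzo surfaces were determined by Logan, V\'arilly-Alvarado, and
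Zureick-Brown~\cite{LVZ}. In characteristic zero, one obtains the analogue
of Theorem~\ref{theorem:main} by passing to a Mori fiber
space~\cite{BCHM}, bounding the generic fiber by Birkar's
theorem~\cite{Birkar}, and applying induction to the base. This is the
strategy that Prokhorov and Shramov~\cite{PS} used for the Jordan
property; compare also~\cite[Lemma~6.3]{Complements}. Chen and
Stapleton~\cite{CS} showed that the bound must grow with~$n$, even
over~$\mathbb{C}$.

In positive characteristic there are boundedness theorems for del Pezzo
surfaces~\cite{Alexeev,BM,BD}, and there is recent work on threefolds in
large characteristic; see~\cite{Jiang} and its references. However, the
Mori fiber space strategy faces two further obstacles. Regular del Pezzo
surfaces over imperfect fields can be unbounded~\cite{Tanaka}. And a Mori
fibration can be inseparable, in which case the image of a very free curve
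has no evident reason to be very free. As far as we know, no bound as in
Theorem~\ref{theorem:main} was previously available for any $n\ge4$ and
any~$p$, even for algebraically closed~$k$.

\begin{question}
Our proof is by contradiction and does not give a value for~$C(n)$. A
product of generic conics shows that $C(n)\ge2^n$. Is there an exponential
upper bound?
\end{question}

\begin{remark}
One consequence is a bound for fields of definition over fields of moduli
for dynamical systems on separably rationally connected varieties
(Corollary~\ref{corollary:FOD}). The automorphism group of the system is
allowed to have order divisible by~$p$.
\end{remark}

The paper is arranged as follows. Section~\ref{section:applications}
contains applications, and Section~\ref{section:prelim} collects facts
about free curves and the Cartier operator. In
Section~\ref{section:fibration} we attach a fibration to any line
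bundle~$A$ that dominates a suitable adjoint bundle. Its fibers are the
base loci of sections vanishing to high order at a generic point. We show
that they have bounded degree (Proposition~\ref{proposition:bounded}) and
that $A$ is very positive along the base
(Proposition~\ref{proposition:base}). In characteristic zero, the study of
such base loci is due to Ein, K\"uchle, and Lazarsfeld~\cite{EKL}, and was
developed by Nakamaye, Hwang--Keum~\cite{HK}, and Ambro--Ito~\cite{AI}.
Where those authors differentiate sections, we extract Frobenius roots in
the sense of~\cite{BMS}.

After two algebraic lemmas in Section~\ref{section:algebra}, we prove the
main theorem in Section~\ref{section:main}. We start from a generically
\'etale linear system whose degree on a free curve is minimal. Minimality
prevents the fibers from being points. If the fibration is inseparable,
then a Wronskian produces a line bundle~$D$ that is positive along the
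fibers, has non-positive degree on the free curve, and can be added to~$A$
many times (Proposition~\ref{proposition:wronskian}). Adding it shrinks the
fibers. So we eventually reach a separable fibration, and we apply
induction to its base. Section~\ref{section:examples} gives two examples
showing that the hypotheses are needed.

\section{Closed Points, Noether's Problem, and Fields of Moduli}
\label{section:applications}

In this section we draw some consequences of
Theorem~\ref{theorem:general}(b), which is Theorem~\ref{theorem:main} for
arbitrary smooth varieties having a very free curve. Nothing here is
needed in the later sections.

\begin{corollary}
\label{corollary:points}
Let $X/k$ be a variety of dimension $n$.
\begin{parts}
\Part{(a)} If $X$ is smooth, projective, and separably rationally
  connected, then $X$ has a closed point of degree at most $C(n)$. If $k$
  is infinite, then such points are Zariski dense.
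\Part{(b)} If $k$ is perfect and $X_\kbar$ is separably dominated by a
  smooth variety having a very free curve, then $\irr_k(X)\le C(n)$. Here
  $X$ may be singular.
\Part{(c)} If $k$ is perfect and $G\subset\GL_n(k)$ is a finite group,
  then $k(x_1,\ldots,x_n)^G$ has degree at most $C(n)$ over a purely
  transcendental extension of~$k$.
\end{parts}
\end{corollary}

\begin{proof}
(a)\enspace Take a map $X\dashrightarrow\PP^n$ of degree at most $C(n)$,
and a valuation of $k(\PP^n)/k$ with residue field~$k$. Any extension of
the valuation to $k(X)$ has residue degree at most $C(n)$, and its center
is the required point. If $k$ is infinite, use the fibers over general
points of $\PP^n(k)$.

(b)\enspace The dominating variety and the map are defined over a finite
separable extension of~$k$. View that variety as a smooth $k$-scheme, and
apply Lemma~\ref{lemma:curves}(b) and Theorem~\ref{theorem:general}(b).

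(c)\enspace Apply (b) to the quotient of $\PP^n$ by $G$.
\end{proof}

For endomorphisms of projective space over number fields and their
completions, Doyle and Silverman~\cite{DS} bounded the degree of a field of
definition over the field of moduli in terms of the dimension and the
degree of the map. Bresciani~\cite{Bresciani} obtained a bound depending
only on the dimension, over all fields of characteristic zero. The next
result allows the underlying variety to vary as well.

\begin{corollary}
\label{corollary:FOD}
Let $k$ be perfect, let $V/\kbar$ be a smooth projective separably
rationally connected variety of dimension~$n$, and let $\varphi:V\to V$ be
a morphism. Suppose that $\Aut(V,\varphi)$ is finite and that
$(V,\varphi)$ is isomorphic to each of its $\Gal(\kbar/k)$-conjugates.
Then $(V,\varphi)$ has a model over an extension of $k$ of degree at most
$C(n)$.
\end{corollary}

\begin{proof}
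We use the canonical model of the quotient, as in~\cite{DE}
and~\cite[\S7]{DS}. Put $G=\Aut(V,\varphi)$. The semilinear automorphisms
of $(V,\varphi)$ form a profinite extension $\Gamma$ of $\Gal(\kbar/k)$
by~$G$. By Galois descent it suffices to split this extension continuously
over an open subgroup of index at most $C(n)$. If $k$ is finite, then the
extension splits, since $\Gal(\kbar/k)\cong\hat\ZZ$.

Suppose that $k$ is infinite. The action of $\Gamma/G$ descends $V/G$ to a
variety $X/k$, and $\irr_k(X)\le C(n)$ by
Corollary~\ref{corollary:points}(b). So the open subset of $X$ over which
$G$ acts freely has a closed point of degree at most $C(n)$. The
stabilizer in $\Gamma$ of a point of $V$ lying above it gives the
splitting.
\end{proof}

\section{Preliminary Results on Free Curves and the Cartier Operator}
\label{section:prelim}

From now until Section~\ref{section:examples}, the variety $X$ is smooth.
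It need not be proper. We write line bundles additively. A line bundle is
\emph{effective} if it has a non-zero global section, and we write
$N\succeq N'$ if a positive multiple of $N-N'$ is effective.

\begin{lemma}
\label{lemma:curves}
\leavevmode
\begin{parts}
\Part{(a)} Let $\gamma$ be a free curve on $X$, and put
  $\deg N=\deg\gamma^*N$. Then $\deg K_X<0$, and $\deg N\ge0$ for every
  effective~$N$. If $D$ is the determinant of a saturated subsheaf of an
  iterated Frobenius pull-back of $\Omega_X$, then $\deg D\le0$.
\Part{(b)} Let $Y$ be a smooth integral quasi-projective $k$-scheme such
  that $Y_\kbar$ has a very free curve, and let $Y\dashrightarrow Z$ be a
  separable dominant map to a variety of positive dimension. Then $Z$ is
  birational over $k$ to a smooth variety having a very free curve.
\end{parts}
\end{lemma}

\begin{proof}
A general deformation of a free curve is free, meets any given dense open
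set, and avoids any given closed set of codimension at least two. Being
very free is also an open condition. See~\cite[II.3]{Kollar}.

(a)\enspace For such a deformation, $\gamma^*\Omega_X$ is a sum of line
bundles of non-positive degree, and so are its Frobenius pull-backs. This
gives the last two assertions. For the first we may factor out a power of
Frobenius and assume that $\gamma$ is separable. Then
$T_{\PP^1}\to\gamma^*T_X$ is non-zero, so $\deg K_X\le-2$.

(b)\enspace We may assume that $Z$ is projective and, after removing a
closed set of codimension at least two, that $Y\to Z$ is a morphism.
By~\cite[Th\'eor\`eme~I.5.2.2]{RG} there is a blow-up $Z'\to Z$ over which
the strict transform of $Y$ is flat. The strict transform is isomorphic to
$Y$ over an open set $Y^\circ$ whose complement has codimension at least
two. The image of $Y^\circ$ in $Z'$ is open, and it is smooth because it
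has a smooth faithfully flat cover. Choose a very free curve in $Y^\circ$
that meets the locus where $T_Y\to T_{Z'}$ is surjective. The pull-back of
$T_{Z'}$ to this curve receives a generically surjective map from an ample
bundle, so it is ample.
\end{proof}

Fix an algebraically closed field $\KK$ of infinite transcendence degree
over~$\kbar$. A point $x\in X(\KK)$ is \emph{generic} if it lies over the
generic point of $X_\kbar$. Evaluation at $x$ then identifies $\kbar(X)$
with a subfield $\kbar(x)\subset\KK$. All generic points are conjugate
under $\Aut(\KK/\kbar)$, and a non-zero section defined over $\kbar$ does
not vanish at any of them. Unless we say otherwise, line bundles are
defined over~$k$, while sections and local rings are taken over~$\KK$. We
write $\gm\subset\Ocal_x$ for the maximal ideal at~$x$.

\begin{definition}
A line bundle $L$ is \emph{separating} if it has sections
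$s_0,\ldots,s_n$ over $k$ such that the functions $u_i=s_i/s_0$,
$1\le i\le n$, form a separating transcendence basis of $k(X)/k$.
Equivalently, $L$ generates $1$-jets at a generic point. A line bundle $N$
is \emph{big} if for every $N_0\in\Pic(X_\kbar)$ there is a $j\ge1$ such
that $jN-N_0$ is effective.
\end{definition}

If $N$ is big, then $jN-N_0$ is effective for all large~$j$, as one sees
by considering $j$ modulo an integer $j_0$ with $j_0N$ effective. It
follows that $N'$ is big whenever $cN'\succeq N$ for some $c\ge1$. A
separating bundle is big. Indeed, the push-forward of $N_0^{-1}$ under
$u:\{s_0\ne0\}\to\mathbb{A}^n$ is a non-zero quasi-coherent sheaf. So it
has a non-zero section, which extends to $X$ after multiplication by a
power of~$s_0$.

Fix a separating bundle $L$ and sections $s_i$ as above. The wedge product
of their $1$-jets is a non-zero section
\[
  J=s_0^{n+1}\,du_1\wedge\cdots\wedge du_n
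  \in H^0\bigl(X,K_X+(n+1)L\bigr),
\]
and $u$ is \'etale where $s_0J\ne0$. Let $Q$ be a power of~$p$. On any
open subset of this locus, a regular function $g$ has a unique expansion
\[
  g=\sum_{0\le\alpha_1,\ldots,\alpha_n<Q} g_\alpha^Q\,u^\alpha
\]
with regular \emph{components} $g_\alpha$. The $\KK$-span of the
components is unchanged if we replace $u$ by $u-u(x)$. After this
replacement, distinct terms of the sum involve distinct monomials in the
Taylor expansion at~$x$. Hence
\begin{equation}
  \label{eqn:order}
  \ord_x g_\alpha > Q^{-1}\ord_x g-n \qquad\text{for $g\ne0$.}
\end{equation}

\begin{definition}
The \emph{moving Seshadri constant} $\e(N)$ is the supremum of the
$t>0$ such that, for some $j\ge1$, a generic point $x$ is an isolated
common zero of the sections of $jN$ that vanish to order at least $jt$
at~$x$. We put $\e(N)=0$ if there is no such~$t$.
\end{definition}

We have $\e(jN)=j\e(N)$, and $N\succeq N'$ implies $\e(N)\ge\e(N')$.
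Part~(b) of the next lemma is a variant of results of
Musta\c{t}\u{a}--Schwede~\cite{MS} and Murayama~\cite{Murayama}, and we
follow their argument.

\begin{lemma}
\label{lemma:cartier}
Let $N$ be a line bundle with a non-zero rational section~$\eta$.
\begin{parts}
\Part{(a)} If $g\eta^Q$ is a global section of $QN$, then each
  $g_\alpha J\eta$ is a global section of $K_X+(n+1)L+N$. In particular,
  this bundle is effective if $N$ is big.
\Part{(b)} If $N$ is big and $\e(N)>n+s$ for an integer $s\ge1$, then
  $K_X+N$ generates $s$-jets at a generic point. In particular, it is
  separating and $\e(K_X+N)\ge s$.
\end{parts}
\end{lemma}

\begin{proof}
For every line bundle $M$, the iterated Cartier operator is an additive
map of sheaves $\Tr:K_X+QM\to K_X+M$. In \'etale coordinates and a local
trivialization it is the surjection
$g\,du\mapsto g_{(Q-1,\ldots,Q-1)}\,du$; see~\cite[\S1.3]{BK}.

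(a)\enspace Take $M=(n+1)L+N$, put $\beta_i=Q-1-\alpha_i$, and apply $\Tr$
to the global section $g\eta^Q\cdot J\cdot s_0^{(n+1)(Q-1)}u^\beta$.

(b)\enspace Choose $t>n+s$ and sections of $jN$ as in the definition of
$\e(N)$. They generate an ideal $\gb\subset\Ocal_x$ with
$\gm^l\subset\gb\subset\gm^{\lceil jt\rceil}$ for some~$l$. The space
$\gb^i/\gb^{i+1}$ is spanned by products of $i$ of these sections with
polynomials in $u$ of degree less than~$l$, and hence by sections of
$lL+ijN$. Choose $j_1$ so that $K_X+j'N-lL$ is effective for all
$j'\ge j_1$. Multiplying by sections of these bundles, we see that
$H^0(K_X+QN)$ surjects onto $\Ocal_x/\gb^r$ with
$r=\lfloor(Q-j_1)/j\rfloor$. For large $Q$ we have
$\gb^r\subset\gm^{Q(n+s)}$, so~\eqref{eqn:order} shows that $\Tr$ maps
$\gb^r$ into $\gm^{s+1}$. Since $\Tr$ is locally surjective,
$H^0(K_X+N)$ surjects onto $\Ocal_x/\gm^{s+1}$.
\end{proof}

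\begin{definition}
Put $A_0=K_X+(n+2)L$. A \emph{gauge} is a line bundle $A$ together with a
non-zero section $\sigma$ of $A-A_0$ defined over~$k$.
\end{definition}

To a gauge and a generic point $x$ we attach the following objects.
\begin{align*}
  \eta &:= \sigma s_0J\in H^0(X,A), &
  U &:= \{\eta\ne0\},\\
  R_j^k &:= \eta^{-j}H^0(X,jA)\subset k(X), &
  R_j &:= R_j^k\otimes_k\KK,\\
  V_t(x) &:= \{g\in R_2:\ord_xg\ge t\}, &
  \ga_t(x) &:= V_t(x)\cdot\Ocal_{U_\KK}.
\end{align*}
We write $S_t(x)\subset U_\KK$ for the zero set of $\ga_t(x)$. It
increases with~$t$. The bundle $A$ is separating, the spaces $R_j$
increase with~$j$, and $R_iR_j\subset R_{i+j}$. We have
$1,u_1,\ldots,u_n\in R_1^k$. Since $A$ is big, every rational function is
a quotient of two elements of some~$R_j$.

\begin{lemma}
\label{lemma:gauge}
Let $i,t\ge1$ be integers.
\begin{parts}
\Part{(a)} If $g\in R_i$ and $\ord_xg\ge(t+n+1)i$, then
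  $g^r\in\ga_t(x)^{ri}$ for some $r\ge1$. In particular, $g$ vanishes to
  order at least $i$ at every point of $S_t(x)$, closed or not.
\Part{(b)} If $y\in S_t(x)$ is a generic point of $X$ and $i\ge2$, then
  \[
    V_{(t+n+1)i}(x)\subset V_i(y)
    \quad\text{and}\quad
    S_i(y)\subset S_{(t+n+1)i}(x).
  \]
\Part{(c)} For all $j$ and $M$ there is a constant $C=C(n,j,M)$ such that
  for every $g\in R_j^k$, the Taylor coefficients of $g$ with respect to
  $u$ of order less than $M$ lie in $R_C^k$.
\end{parts}
\end{lemma}

\begin{proof}
(a)\enspace Let $Q$ be large and $r=\lfloor Q/i\rfloor$. Then
$g^r\in R_Q$ and $\ord_xg^r\ge(t+n)Q$. The components of $g^r$ lie in
$R_2$ by Lemma~\ref{lemma:cartier}(a), and they have order at least $t$
by~\eqref{eqn:order}. So $g^r\in\ga_t(x)^Q\subset\ga_t(x)^{ri}$.

(b)\enspace This follows from (a), since $R_2\subset R_i$.

(c)\enspace Let $H$ be the divisor of $\eta$, and let $\Pcal$ be the
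vector bundle of jets of functions of order less than~$M$. If a function
has poles at most $jH$, then its jet is a rational section of $\Pcal$ with
poles at most $(j+M)H$. The jets of the monomials $u^\alpha$ with
$|\alpha|<M$ form a frame of $\Pcal$ over~$U$. Up to sign, their wedge
product is $(du_1\wedge\cdots\wedge du_n)^{\kappa}$ for some
$\kappa=\kappa(n,M)$, and so has zeros at most~$\kappa H$. By Cramer's
rule, the coordinates of the jet of $g$ in this frame have poles bounded
by a multiple of $H$ that depends only on $n,j,M$. The Taylor coefficients
are linear combinations of these coordinates whose coefficients are
polynomials in $u$ of degree less than~$M$.
\end{proof}

\section{Fibrations of Bounded Degree on General Varieties}
\label{section:fibration}

No rational curves are needed in this section. To avoid a long chain of
quantifiers, we fix $n$ and work with a sequence of data
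\[
  (k_\nu,X_\nu,L_\nu,s_{0,\nu},\ldots,s_{n,\nu},A_\nu,\sigma_\nu),
  \qquad \nu=1,2,\ldots,
\]
as in Section~\ref{section:prelim}. The characteristic may vary
with~$\nu$. We fix a non-principal ultrafilter on the indices and drop
$\nu$ from the notation. Every assertion is understood to hold for a set
of indices in the ultrafilter.

A positive quantity is \emph{bounded} if, in this sense, it is less than
some constant independent of~$\nu$. Otherwise it is \emph{unbounded}, and
then it exceeds every such constant. A \emph{fixed} integer is one that
does not depend on~$\nu$. The letter $C$ denotes a fixed integer, which may
change from line to line. If a property holds for each fixed integer
$t\ge t_0$, then there is an unbounded $T$ such that it holds for all
$t_0\le t\le T$. Indeed, we may let $T_\nu$ be the largest integer at most
$\nu$ that works.

For fixed $t\ge1$, the local dimension $\dim_xS_t(x)$ does not depend on
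the generic point~$x$. It equals a fixed integer between $0$ and~$n$, which
is non-decreasing in~$t$.

\begin{definition}
The \emph{fiber dimension} of the gauge is the largest value $f$ of
$\dim_xS_t(x)$ as $t$ ranges over the fixed positive integers. We put
$z=n-f$, and we choose a fixed $t_0\ge2$ at which the value $f$ is
attained.
\end{definition}

\begin{proposition}
\label{proposition:fibration}
There are an unbounded integer $T$ and, for each generic~$x$, an
irreducible closed subset $F_x\subset S_{t_0}(x)$ of dimension $f$ with
the following properties.
\begin{parts}
\Part{(a)} For $t_0\le t\le T$, the sets $S_t(x)$ and $F_x$ agree
  near~$x$.
\Part{(b)} Let $y$ be a generic point of $F_x$ over $\overline{k(x)}$.
  Then $y$ is a generic point of~$X$, we have $F_y=F_x$, and $x$ is a
  generic point of $F_y$ over $\overline{k(y)}$.
\Part{(c)} The field $E$ of functions in $\kbar(X)$ that are constant on
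  $F_x$ is algebraically closed in $\kbar(X)$ and has transcendence
  degree $z$ over~$\kbar$. Its image $E(x)\subset\KK$ has the same perfect
  closure as the smallest field of definition of $F_x$
  containing~$\kbar$.
\end{parts}
\end{proposition}

\begin{proof}
Choose an unbounded $T_1$ with $\dim_xS_{T_1}(x)=f$, and put
$T=\lfloor T_1/(t_0+n+1)\rfloor$. Let $F$ be an $f$-dimensional component
of $S_{t_0}(x)$ through~$x$. It is also a component of $S_{T_1}(x)$. A
generic point $y$ of $F$ over $\overline{k(x)}$ lies on no other component
of $S_{T_1}(x)$, and it is generic in $X$ because it specializes to~$x$.

For $t_0\le t\le T$, Lemma~\ref{lemma:gauge}(b) gives
$S_t(y)\subset S_{T_1}(x)$. Since $\dim_yS_t(y)=f$, the set $S_t(y)$
agrees with $F$ near~$y$. This proves (a) at~$y$, and hence at every
generic point. It also shows that $F_x=F=F_y$. The field $\kbar(x,y)$ has
transcendence degree $n+f$ over~$\kbar$, hence $f$ over $\kbar(y)$. This
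completes the proof of~(b).

Let $\Delta$ be the field of definition in~(c). The set $F$ is stable
under $\Aut(\KK/\kbar(x))$ and under $\Aut(\KK/\kbar(y))$, so $\Delta$
lies in the perfect closures of both $\kbar(x)$ and $\kbar(y)$. Since $y$
is generic on $F$ over~$\Delta$, the transcendence degree of $\Delta$
is~$z$. An automorphism of $\KK/\kbar$ taking $x$ to $y$ preserves~$F$, so
it fixes~$\Delta$ pointwise. Thus if $g\in\kbar(X)$ and $g(x)\in\Delta$,
then $g(y)=g(x)$, which means that $g\in E$. Conversely, if $g\in E$, then
$g(x)$ is fixed by $\Aut(\KK/\Delta)$. So $E(x)$ and $\Delta$ have the
same perfect closure. Finally, $E$ is algebraically closed in $\kbar(X)$
because $F$ is irreducible.
\end{proof}

We fix $x$ and $y$ as in (b), and we give $F=F_x$ its reduced structure.
Let $Z/\kbar$ be a smooth model of~$E$, let
$\pi:X_\kbar\dashrightarrow Z$ be the induced map, and put
$\zeta=\pi(x)=\pi(y)$. Near $x$ and~$y$, the variety $F$ is the reduced
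fiber of $\pi$ over~$\zeta$. After renumbering, we may assume that
\[
  v=(u_{z+1},\ldots,u_n)
\]
is a system of \'etale coordinates on $F$ at~$x$. Let $I\subset\Ocal_x$
be the ideal of~$F$.

\begin{proposition}
\label{proposition:bounded}
\leavevmode
\begin{parts}
\Part{(a)} The degree $[\KK(F):\KK(v)]$ is bounded.
\Part{(b)} For each fixed $l$ there is a fixed $M$ such that every
  $g\in R_l$ with $g|_F\ne0$ satisfies $\ord_x(g|_F)<M$.
\Part{(c)} The ideal $I$ is generated by polynomials in $u$ of bounded
  degree.
\Part{(d)} We have $I^C\subset\ga_{t_0}(x)\Ocal_x\subset I$.
\end{parts}
\end{proposition}

\begin{proof}
Take a fixed $t\ge t_0$. Let $(\Ocal_F,\gm_F)$ be the local ring of
$X_\KK$ along~$F$, which is regular of dimension~$z$. The ideal
$\ga_t(x)\Ocal_F$ is $\gm_F$-primary. Since $\KK$ is infinite, there are
$\tau_1,\ldots,\tau_z\in V_t(x)$ generating a reduction $\gq$ of this
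ideal. The Brian\c{c}on--Skoda theorem of Lipman and Sathaye~\cite{LS}
says that the integral closure of $\gq^{j+z}$ lies in $\gq^{j+1}$. (If
$z=0$, then $\gq=0$, and what follows is still valid.)

Let $h(j)$ be the dimension over $\KK$ of the image of $R_j$ in
$\Ocal_F/\gq$. We claim that
\begin{equation}
  \label{eqn:hilbert}
  h(j)\le Cj^f\qquad\text{for all $j\ge1$.}
\end{equation}
Take elements $g_i\in R_j$ that are linearly independent modulo~$\gq$. The
$\tau_i$ form a regular sequence, so the products
$g_i\tau^\alpha\in R_{3j}$ with $|\alpha|\le j$ are linearly independent
modulo $\gq^{j+1}$. On the other hand, suppose that $g\in R_{3j}$ has
order at least $(t+n+1)(3j+n)$ at~$x$. By Lemma~\ref{lemma:gauge}(a) it is
integral over $\gq^{3j+n}$, so it lies in $\gq^{j+1}$. Hence
\[
  h(j)\binom{j+z}{z}\le\dim\Ocal_x/\gm^{(t+n+1)(3j+n)}
  \le\bigl((t+n+1)(3j+n)\bigr)^n,
\]
which proves~\eqref{eqn:hilbert}.

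(a)\enspace Let $d=[\KK(F):\KK(v)]$. Some $R_{j_0}$ contains $d$ elements
whose restrictions to $F$ are linearly independent over $\KK(v)$. Then
$h(j_0+j)\ge d\binom{j+f}{f}$. Letting $j\to\infty$ for each $\nu$
separately, we get $d\le f!\,C$.

(b)\enspace There are $\binom{d+f+1}{f+1}$ monomials of degree at most $d$
in $f+1$ variables. So~\eqref{eqn:hilbert} gives a fixed~$d$, depending on
$l$ and~$t$, such that every $g\in R_l$ satisfies a relation
\begin{equation}
  \label{eqn:relation}
  P(g,v)\in\gq,\qquad P\ne0,\qquad\deg P\le d.
\end{equation}
If $g|_F\ne0$, then we restrict to $F$ and cancel a power of~$g$. We find
that $g|_F$ divides a non-zero polynomial in $v$ of degree at most~$d$.
Thus $\ord_x(g|_F)\le d$.

(c)\enspace For $i\le z$, let $P_i$ be the irreducible polynomial with
$P_i(u_i,v)=0$ on~$F$. It is separable in its first variable, so the
elements $P_i(u_i,v)$ generate~$\gm_F$. Their degrees are at most~$d$,
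by~\eqref{eqn:relation}. The space of all polynomials in $u$ of degree at
most $d$ that vanish on $F$ is defined over $\overline{k(y)}$, and $x$ is
generic on $F$ over that field. So this space generates the ideal of $F$
at~$x$.

(d)\enspace The polynomial in~\eqref{eqn:relation} for $g=u_i$ is the
product of a power of $P_i$ and a polynomial that gives a unit
of~$\Ocal_F$. Hence $P_i(u_i,v)^d\in\gq$, and therefore
$\gm_F^{nd}\subset\ga_t(x)\Ocal_F$. We apply this with $y$ in place of $x$
and with $t=(t_0+n+1)t_0$. Since $x$ is generic on $F$ over
$\overline{k(y)}$, we get $I^C\subset\ga_t(y)\Ocal_x$. Now
$x\in S_{t_0}(y)$, so Lemma~\ref{lemma:gauge}(b) gives
$\ga_t(y)\subset\ga_{t_0}(x)$. The second inclusion holds because
$F\subset S_{t_0}(x)$.
\end{proof}

The next proposition bounds the inseparability of the field of definition
of~$F$, and it transfers the vanishing in
Proposition~\ref{proposition:fibration}(a) to the base.

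\begin{proposition}
\label{proposition:base}
There are a bounded power $q\ge1$ of $p$ and a $\kbar$-subspace
$B\subset E$ containing~$1$ with the following properties.
\begin{parts}
\Part{(a)} The variety $F$ is defined over $k(x)^{1/q}$.
\Part{(b)} There is a non-zero $h\in k(X)$ with
  $hB\subset R_C^k\otimes_k\kbar$.
\Part{(c)} There is an unbounded integer $T'$ such that $\zeta$ is an
  isolated common zero of the elements of $B\otimes_\kbar\KK$ that vanish
  to order at least $T'$ at~$\zeta$.
\end{parts}
\end{proposition}

\begin{proof}
Choose a fixed $l\ge2$ that is at least the degree in
Proposition~\ref{proposition:bounded}(c), and then choose $M\ge t_0$ as in
Proposition~\ref{proposition:bounded}(b). Let $c$ be the exponent in
Proposition~\ref{proposition:bounded}(d). We identify $\hat\Ocal_x$ with
$\KK[[\xi]]$, where $\xi=u-u(x)$. The subspace
$\Lambda=(I+\gm^M)/\gm^M$ can be described as
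\begin{equation}
  \label{eqn:Lambda}
  \Lambda=\bigl\{g\bmod\gm^M :
  g\in\Ocal_x,\ g^c\in\ga_{t_0}(x)\Ocal_x+\gm^{cM}\bigr\}.
\end{equation}
Indeed, every $g\in I$ satisfies the condition, and the condition forces
$\ord_x(g|_F)\ge M$.

Let $\KK^*$ be the ultraproduct of the fields~$\KK$. It is algebraically
closed. The elements $g(x)$, where $g\in R_j^k$ for some fixed~$j$, form a
subring of~$\KK^*$. Let $\Phi$ be its fraction field. By
Lemma~\ref{lemma:gauge}(c), the image of $R_2$ in $\KK^*[\xi]/(\xi)^{cM}$
is a subspace defined over~$\Phi$. The image of $\ga_{t_0}(x)$ is the ideal
generated by the intersection of this subspace with $(\xi)^{t_0}$, so it
too is defined over~$\Phi$. By~\eqref{eqn:Lambda}, the ultraproduct of the
spaces $\Lambda$ is stable under $\Aut(\KK^*/\Phi)$. Its equations in
reduced echelon form therefore have coefficients in $\Phi^{1/q}$, where
$q$ is a fixed power of the characteristic exponent of~$\KK^*$. Either
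$\KK^*$ has characteristic zero and $q=1$, or $p$ is fixed and $q$ is a
power of~$p$.

Compose these equations with the Taylor expansion and use
Lemma~\ref{lemma:gauge}(c) again. We obtain a bounded number of linear
forms $\lambda_i$ on~$R_l$ and a non-zero $h_0\in R_C^k$ such that
\begin{equation}
  \label{eqn:forms}
  h_0(x)\lambda_i(g)^q\in\{g'(x):g'\in R_C^k\}
  \qquad\text{for all $g\in R_l^k$.}
\end{equation}
By the choice of~$M$, their common kernel consists of the elements of
$R_l$ that vanish on~$F$.

(a)\enspace By~\eqref{eqn:forms}, the space of polynomials in $u$ of
degree at most $l$ vanishing on $F$ is defined over $k(x)^{1/q}$. Its zero
scheme in $U$ is smooth at the rational point~$x$, and $F$ is the
component through~$x$. This proves~(a).

(b)\enspace Choose $\phi_1=1,\phi_2,\ldots,\phi_\rho\in R_2^k$ whose
restrictions form a basis of $R_2|_F$. The number $\rho$ is bounded. For
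$g\in R_2^k$, write
\[
  g|_F=\sum_ic_i(g)\,\phi_i|_F,\qquad c_i(g)\in\KK.
\]
Apply the forms in~\eqref{eqn:forms} and solve by Cramer's rule. This gives
$c_i(g)^q=b_i(g)(x)$ with $b_i(g)\in h^{-1}R_C^k$, where $h$ does not
depend on $g$ or~$i$. The numbers $c_i(g)$ lie in every field of
definition of~$F$ containing~$\kbar$, so $b_i(g)\in E$ by
Proposition~\ref{proposition:fibration}(c). Let $B$ be the $\kbar$-span of
all the $b_i(g)$. It contains $b_1(1)=1$.

(c)\enspace By (a) and Proposition~\ref{proposition:fibration}(c), the
variety $F$ is defined over $E(x)^{1/q}$. Hence the compositum
$\kbar(X)E^{1/q}$ is a regular extension of $E^{1/q}$. Choose smooth models
$Y$ and $Z'$ of these two fields such that $Y\to U$ is an injective
morphism and $Y\to Z'$ is smooth with geometrically integral fibers. Let
$\zeta'\in Z'(\KK)$ be the point above~$\zeta$. The fiber $Y_{\zeta'}$ is
an open subset of~$F$ containing~$x$.

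For $g\in R_2^k$ we have $g=\sum b_i(g)^{1/q}\phi_i$ on~$Y$. By linearity,
every $g\in R_2$ has an expression
\[
  g=\sum_i\beta_i(g)\,\phi_i,\qquad
  \beta_i(g)\in\Ocal_{Z',\zeta'},\qquad
  \beta_i(g)^q\in B\otimes\KK.
\]
Let $g\in V_T(x)$. By Lemma~\ref{lemma:gauge}(a), it vanishes to order at
least $T'=\lfloor T/(t_0+n+1)\rfloor$ along~$F$, and hence also along
$Y_{\zeta'}$. The $\phi_i$ are linearly independent on this fiber of a
smooth morphism, so
\[
  \ord_\zeta\bigl(\beta_i(g)^q\bigr)=\ord_{\zeta'}\beta_i(g)\ge T'.
\]
Here the first order is computed on~$Z$ and the second on~$Z'$. If all of
these $\beta_i(g)$ vanished on a curve through~$\zeta'$, then $V_T(x)$
would vanish on the preimage of that curve. This would give
$\dim_xS_T(x)>f$, which is false.
\end{proof}

\section{Two Algebraic Lemmas}
\label{section:algebra}

The lemmas in this section will be used to analyze an inseparable
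fibration. The first says that the kernel of its codifferential must vary
along the fibers. This phenomenon was exploited by Ji and
Waldron~\cite{JW} in their study of geometrically non-reduced varieties.

\begin{lemma}
\label{lemma:jacobson}
Let $E\subset E'$ be finitely generated extensions of $\kbar$ such that
$E$ is algebraically closed in~$E'$ and $E'/E$ is not separable. Then the
kernel of
$\Omega_{E/\kbar}\otimes_EE'\to\Omega_{E'/\kbar}$
is not of the form $\Ncal\otimes_EE'$ for a subspace
$\Ncal\subset\Omega_{E/\kbar}$.
\end{lemma}

\begin{proof}
Suppose that it is. Then $\Ncal\ne0$, by inseparability. The derivations
of $E$ that annihilate $\Ncal$ are exactly those that extend to
derivations of~$E'$. So they form a proper $E$-subspace $\mathfrak{g}$ of
the derivations of $E$ that is closed under brackets and $p$'th powers. By
Jacobson's theorem~\cite{Jacobson}, the field of constants of
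$\mathfrak{g}$ has index $p^{\dim\mathfrak{g}}$ in~$E$. It therefore
contains an element $g\notin E^p$. Then $dg\in\Ncal$, so $g$ is a $p$'th
power in~$E'$. This is impossible, since $E$ is algebraically closed
in~$E'$.
\end{proof}

\begin{lemma}
\label{lemma:additive}
\textup{(Hironaka~\cite{Hironaka}, Giraud~\cite{Giraud})}
Let $\kappa$ be a perfect field of characteristic~$p$, and let $G$ be a
graded subalgebra of $\kappa[\xi_1,\ldots,\xi_n]$ that is stable under all
Hasse derivatives. Then
$G=\kappa[\omega_1^{w_1},\ldots,\omega_r^{w_r}]$ for some independent
linear forms $\omega_i$ and some powers $1\le w_1\le\cdots\le w_r$
of~$p$.
\end{lemma}

\begin{proof}
We include the short argument. The spaces of linear forms
$\{\omega:\omega^{p^e}\in G\}$ increase with~$e$. In coordinates
$\omega_i$ adapted to them, the elements $\omega^{p^e}\in G$ generate a
subalgebra $G'$ of the stated form. Suppose that $G\ne G'$, and take a
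homogeneous $g\in G\smallsetminus G'$ of least degree. We may assume that
none of its monomials lies in~$G'$.

Let $\omega^\beta$ be a monomial of~$g$. There is an $i$ with $\beta_i>0$
such that $\omega_i^w\notin G'$, where $w$ is the largest power of $p$
dividing~$\beta_i$. Since $\binom{\beta_i}{w}\ne0$ in~$\kappa$, the Hasse
derivative that takes $\omega^\beta$ to a multiple of $\omega_i^w$ takes
$g$ to an element of $G\smallsetminus G'$ of degree~$w$. By minimality,
$\omega^\beta=\omega_i^w$. As this holds for every monomial, $g$ is the
$w$'th power of a linear form. Thus $g\in G'$, a contradiction.
\end{proof}

\section{An Irrationality Bound for Varieties with Free Curves}
\label{section:main}

We now state the general form of our result. Part~(b) contains
Theorem~\ref{theorem:main}.

\begin{theorem}
\label{theorem:general}
For every $n\ge1$ there are constants $C_1(n)$ and $C(n)$ such that the
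following hold for every smooth variety $X$ of dimension $n$ over a field
$k$ of characteristic $p>0$.
\begin{parts}
\Part{(a)} Suppose that $X$ has a free curve. Then there are a power
  $q\le C_1(n)$ of $p$ and, putting $k_1=k^{1/q}$, a field
  $k_1\subset E_1\subset k_1(X)$ such that $k_1(X)/E_1$ is separable of
  positive transcendence degree, and $k_1(X)$ has degree at most $C_1(n)$
  over a purely transcendental extension of~$E_1$.
\Part{(b)} Suppose that $X$ has a very free curve. Then
  $\irr_k(X)\le C(n)$.
\end{parts}
\end{theorem}

The main step is the following proposition, in which we keep the notation
and conventions of Section~\ref{section:fibration}. By
Proposition~\ref{proposition:base}(a), the conormal space of $F$ at $x$ is
defined over $k(x)^{1/q}$. It therefore determines a saturated subsheaf of
the pull-back of $\Omega_X$ by the absolute $q$-power Frobenius. We let
\[
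  D:=\text{the determinant of this subsheaf.}
\]
This is a line bundle on~$X$, defined over~$k$.

\begin{proposition}
\label{proposition:wronskian}
Suppose that $\kbar(X)/E$ is not separable. Then there is an unbounded
$\theta$ with the following property. For every integer
$1\le s\le\theta$, some positive multiple $j(A+sD)$ has a section that is
not identically zero on $F$ and has order at least $4^{-n}js$ at~$x$. In
particular, $A+sD\succeq0$.
\end{proposition}

\begin{proof}
The hypothesis implies that $1\le z<n$. With $C$, $q$, and $T'$ as in
Proposition~\ref{proposition:base}, put
\[
  \theta=\frac{T'}{3Cq(z+1)}.
\]
For the rest of the proof the index $\nu$ is held fixed. An auxiliary
integer~$a$, divisible by~$4$, will tend to infinity.

\emph{Step 1: Leading forms of functions on the base.}
Let $(\Ocal_\zeta,\gn)$ be the local ring of $Z_\KK$ at~$\zeta$, and put
\[
  \gn_a(x)=\{g\in\Ocal_\zeta:\ord_x(\pi^*g)\ge a\},
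  \qquad \ell(a)=\dim\Ocal_\zeta/\gn_a(x).
\]
We define $\gn_a(y)$ in the same way, and it has the same colength. Let
\[
  G=\bigoplus_iG_i\subset\kbar(X)[\xi]
  =\operatorname{Sym}\Omega_{\kbar(X)/\kbar}
\]
be the algebra spanned by the leading forms of the power series
$\sum_jc_j(u)g_j(u+\xi)$ with $c_j\in\kbar(X)$ and $g_j\in E$. Here
$g_j(u+\xi)$ denotes the Taylor series of~$g_j$. Evaluating $G$ at $x$ or
$y$ and extending scalars to $\KK$ gives the graded ring of the
corresponding filtration of~$\Ocal_\zeta$.

Apply the Hasse derivative $\partial^{(\alpha)}$ to the coefficients
$c_j$ of such a series. This differentiates with respect to $u$ while
keeping $u+\xi$ constant. If the leading form was~$P$, then the new series
is $(-1)^{|\alpha|}\partial_\xi^{(\alpha)}P$ plus terms of degree greater
than $\deg P-|\alpha|$. So $G$ is stable under Hasse derivatives. By
Lemma~\ref{lemma:additive}, over $\kbar(X)^{1/w}$ for a large power $w$
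of~$p$, it is generated by powers
$\omega_1^{w_1},\ldots,\omega_r^{w_r}$ of independent linear forms, with
$w_1\le\cdots\le w_r$.

Elements of $\gn$ vanish on~$F$, so the $\omega_i$ are conormal to $F$ and
$r\le z$. On the other hand, the completed local ring at $x$ of the slice
$\{v=v(x)\}$ is regular of dimension $z$ and finite
over~$\hat\Ocal_\zeta$. It follows that $\ell(a)$ is at least a positive
constant times~$a^z$. Thus $r=z$, and the $\omega_i$ form a basis of the
conormal space.

\emph{Step 2: A determinant.}
Let $\Gcal_i\subset\operatorname{Sym}^i\Omega_{X_\kbar}$ be the saturated
subsheaf with generic fiber~$G_i$. We compute its determinant in
$\Pic(X_\kbar)\otimes\QQ$. For this purpose we may pass to the Frobenius
cover with function field $\kbar(X)^{1/w}$ and discard closed sets of
codimension at least two.

The spans of $\omega_1,\ldots,\omega_j$ for $1\le j\le z$ then define a
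flag of subbundles of the pull-back of~$\Omega_X$. Its successive quotients
$N_1,\ldots,N_z$ satisfy $\sum N_j=D/q$. The $w_j$ are non-decreasing
powers of~$p$, so any local frame adapted to this flag may be used in
place of the~$\omega_j$. Hence $\Gcal_i$ has a local frame of monomials in
the $\omega_j^{w_j}$, with triangular transition matrices. Therefore
\[
  \sum_{i<a}\det\Gcal_i=\sum_{j=1}^ze_j(a)N_j,
  \qquad e_j(a)=\sum_\alpha w_j\alpha_j,
\]
where $\alpha$ runs over the $\ell(a)$ vectors of non-negative integers
with $\sum w_j\alpha_j<a$. Comparing these sums with integrals over a
simplex gives
\begin{equation}
  \label{eqn:asymptotics}
  e_j(a)\sim\frac{a\,\ell(a)}{z+1}
  \qquad\text{and}\qquad
  \ell(a/4)\sim4^{-z}\ell(a).
\end{equation}
The important point is that the first asymptotic does not depend on~$j$.

\emph{Step 3: Wronskians.}
By Proposition~\ref{proposition:base}(c), there is a finite-dimensional
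subspace $B_0\subset B$ containing $1$ such that
$(B_0\otimes\KK)\cap\gn^{T'}$ generates an $\gn$-primary ideal~$\gb$.
Choose a finite-dimensional subspace $B_1\subset E$ that spans
$\Ocal_\zeta/\gb$ over~$\KK$. Put $b=\lceil2a/T'\rceil$, and let $H$ be
the $\kbar$-span of $B_1B_0^b$. Then $H\otimes\KK$ surjects onto
$\Ocal_\zeta/\gb^b$, and hence onto $\Ocal_\zeta/\gn^{2a}$.

By Proposition~\ref{proposition:base}(b), multiplication by a single
rational section over $\kbar$ identifies $H$ with a space of global
sections of $(Cb+l)A$, where $l$ does not depend on~$a$. Outside
codimension two, the saturation of the sheaf generated by their
$(a-1)$-jets is a subbundle of the jet bundle, of rank $\ell(a)$. The
graded pieces of this subbundle inject into the sheaves
$\Gcal_i\otimes(Cb+l)A$, and these maps are isomorphisms at generic points.
So the wedge product of the jets of
$h_1,\ldots,h_{\ell(a)}\in H\otimes\KK$ is a global section $W$ of
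\[
  M_a:=\ell(a)(Cb+l)A+\sum_{i<a}\det\Gcal_i.
\]
We have $W(y)\ne0$ if the $h_i$ form a basis of $\Ocal_\zeta/\gn_a(y)$.

\emph{Step 4: A Wronskian that vanishes to high order.}
The maps from $\gn/\gn^2$ to the cotangent spaces at $x$ and $y$ have
kernels of the same dimension. These kernels are different. Otherwise the
ratios of the Pl\"ucker coordinates of the kernel in
Lemma~\ref{lemma:jacobson} would be constant on~$F$ and would lie in~$E$,
contrary to that lemma. So there is a $g\in\gn$ with
\[
  \ord_x\pi^*g\ge2\qquad\text{and}\qquad\ord_y\pi^*g=1.
\]

Multiply $g^{3a/4}$ by lifts of a basis of $\Ocal_\zeta/\gn_{a/4}(y)$. We
obtain $\ell(a/4)$ elements that are linearly independent modulo
$\gn_a(y)$ and have order at least $3a/2$ at~$x$. Replace them by elements
of $H\otimes\KK$ that are congruent to them modulo~$\gn^{2a}$, and add
further elements of $H\otimes\KK$ to get a basis of
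$\Ocal_\zeta/\gn_a(y)$. The $(a-1)$-jet of each of the first $\ell(a/4)$
elements vanishes to order at least $a/2$ at~$x$. Hence the Wronskian of
this basis satisfies
\[
  W(y)\ne0\qquad\text{and}\qquad\ord_xW\ge\tfrac12a\,\ell(a/4).
\]

Put $\mu=a\ell(a)/\bigl(q(z+1)\bigr)$. Since $1\le z<n$, it follows
from~\eqref{eqn:asymptotics} that $\ord_xW\ge4^{-n}\mu$ for large~$a$. It
also follows that
\[
  \frac1\mu M_a=\frac{2}{3\theta}A+D+o(1),
\]
where $o(1)$ is a rational linear combination of $A,N_1,\ldots,N_z$ whose
coefficients tend to zero. Since $A$ is big and $s\le\theta$, the class
$A+sD-(s/\mu)M_a$ has an effective multiple for large~$a$. A non-zero
section over $\kbar$ of a sufficiently divisible multiple does not vanish
at~$y$. Its product with the corresponding power of $W$ is the required
section.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:general}}]
(a)\enspace Suppose that no constant works. For each $\nu$ choose a
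variety $X_\nu/k_\nu$ with a free curve for which the conclusion fails
with $C_1(n)=\nu$. We adopt the conventions of
Section~\ref{section:fibration}, and we measure degrees of line bundles on
the free curve. Very ample bundles are separating, and separating bundles
have non-negative degree by Lemma~\ref{lemma:curves}(a). So we can choose
\[
  L:=\text{a separating line bundle of least degree.}
\]

Put $m=n+2$. We call a gauge $A$ \emph{admissible} if there are a line
bundle $L'$ and a fixed integer $c\ge1$ such that
\begin{equation}
  \label{eqn:admissible}
  \deg L'\le\deg L\qquad\text{and}\qquad c(K_X+mL')\succeq A.
\end{equation}
The gauge $A_0$ is admissible. Choose an admissible gauge $A$ whose fiber
dimension $f$ is as small as possible, and put $M=K_X+mL'$.

\emph{The fiber dimension is positive.}
Suppose that $f=0$. Proposition~\ref{proposition:fibration}(a) gives
$\e(A)\ge T/2$. So $M$ is big and $\e(M)$ is unbounded. Applying
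Lemma~\ref{lemma:cartier}(b) $m-1$ times, we find that the same is true of
\[
  M+(m-1)K_X=m(L'+K_X),
\]
and hence of $L'+K_X$. One more application shows that $L'+2K_X$ is
separating. But $\deg K_X<0$, so this contradicts the choice of~$L$.

\emph{The extension $\kbar(X)/E$ is separable.}
Suppose not, and let $\theta$ be as in
Proposition~\ref{proposition:wronskian}. Choose an unbounded integer $s$
with $5cms\le\theta$. The bundle $N=2A+msD$ is big, so $A_0+N$ has a
non-zero section $\sigma_1$ over~$k$ by Lemma~\ref{lemma:cartier}(a).
Consider the gauge
\[
  A'=A+A_0+N,\qquad\sigma'=\sigma\sigma_1.
\]
It is admissible, with $L'+sD$ and $5c$ in place of $L'$ and~$c$. Indeed,
$\deg D\le0$ by Lemma~\ref{lemma:curves}(a), and
\begin{align*}
  5c(M+msD)-A'
  &\succeq 5A+5cmsD-(3A+A_0+msD)\\
  &\succeq A+(5c-1)msD\succeq0.
\end{align*}

We use primes for the objects attached to~$A'$. Then $R_2\subset R_2'$, so
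for every fixed $t\ge t_0$ the set $S_t'(x)$ is contained in $F$ near~$x$.
The bundle $A'-(A+msD)$ is effective. Hence
Proposition~\ref{proposition:wronskian} provides a $j\ge1$ and a function
$g\in R_j'$ with
\[
  g|_F\ne0\qquad\text{and}\qquad\ord_xg\ge4^{-n}msj.
\]
Since $s$ is unbounded, Lemma~\ref{lemma:gauge}(a) shows that $g$ vanishes
on $S_t'(x)$ for every fixed~$t$. So the fiber dimension of $A'$ is less
than~$f$, contrary to the choice of~$A$.

\emph{Descent to $k_1$.}
Let $q$ be as in Proposition~\ref{proposition:base}, and put
$k_1=k^{1/q}$, $\kappa=k(x)^{1/q}$, and $E_1=E\cap k_1(X)$. We claim that
$E=E_1\otimes_{k_1}\kbar$. The extension $\kappa/k_1$ is regular and $F$
is a geometrically integral variety over~$\kappa$. So $\kappa(F)$ is
linearly disjoint from $\kbar$ over~$k_1$. Given $g\in E$, write
$g=\sum\lambda_ig_i$ with $g_i\in k_1(X)$ and with $\lambda_i\in\kbar$
linearly independent over~$k_1$. Then
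\[
  \sum_i\lambda_i\bigl(g_i|_F-g_i(x)\bigr)=0.
\]
By linear disjointness each $g_i$ is constant on~$F$, which proves the
claim.

Thus $k_1(X)/E_1$ is separable of transcendence degree $f>0$. The
extension $\kbar(X)/E$ is regular and its geometric generic fiber is
birational to~$F$, so
\[
  [k_1(X):E_1(v)]=[\kbar(X):E(v)]=[\KK(F):\KK(v)].
\]
This degree is bounded by Proposition~\ref{proposition:bounded}(a), and
$q$ is also bounded. That contradicts the choice of the~$X_\nu$ and
proves~(a).

(b)\enspace We may assume that $C_1(n)\ge1$. Put $C(0)=1$ and
$C(n)=C_1(n)^{n+1}C(n-1)$, and argue by induction on~$n$. Take $q$ and
$E_1$ as in~(a). If $E_1$ is algebraic over~$k_1$, then $E_1=k_1$.
Otherwise Lemma~\ref{lemma:curves}(b) shows that $E_1$ is the function
field of a smooth $k_1$-variety of dimension less than $n$ that has a very
free curve. In either case $E_1$ has degree at most $C(n-1)$ over a purely
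transcendental extension of~$k_1$. Hence there are $y_1,\ldots,y_n$ with
\[
  [k_1(X):k_1(y_1,\ldots,y_n)]\le C_1(n)C(n-1).
\]
The functions $y_i^q$ lie in $k(X)$, and
\[
  [k(X):k(y_1^q,\ldots,y_n^q)]
  =q^n\,[k_1(X):k_1(y_1,\ldots,y_n)]\le C(n).
\]
This completes the proof of Theorem~\ref{theorem:general}.
\end{proof}

\section{The Roles of Separability and Smoothness}
\label{section:examples}

We conclude with two examples. In each of them the characteristic and the
dimension are fixed, while the least degree of a closed point is
arbitrarily large. The ground fields are infinite, so $\irr_k$ is
arbitrarily large as well.

\begin{example}
Let $p$ be odd, let $d=p^e+1$, and let $k=\FF_p(a_0,\ldots,a_3)$. The
smooth surface
\[
  a_0x_0^d+a_1x_1^d+a_2x_2^d+a_3x_3^d=0
\]
is unirational over~$\kbar$, by a theorem of Shioda~\cite{Shioda}. Take a
valuation of $k$ for which the values of the $a_i$ form a basis of the
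value group, and extend it to the residue field of a closed point. Two
non-zero terms of the equation have the same value. So the value of some
$a_i/a_j$ with $i\ne j$ becomes divisible by~$d$, and the point has degree
at least~$d$. Thus Theorem~\ref{theorem:main} fails for varieties that are
only rationally connected.
\end{example}

\begin{example}
Let $q=p^e>1$ and $k=\FF_p(a,b)$. The affine curve
\[
  y^q=x+ax^q+b
\]
is rational over~$\kbar$, with parameter $y-a^{1/q}x-b^{1/q}$. Take a
valuation of $k$ for which the values of $a$ and $b$ are negative and form
a basis of the value group, and extend it to the residue field of a closed
point. The value of $x$ exceeds that of $ax^q$ or that of~$b$. So two of
the terms $y^q$, $ax^q$, $b$ have the same finite value, and the point has
degree at least~$q$. Thus Corollary~\ref{corollary:points}(b) fails over
imperfect fields. Over such fields, the requirement that the very free
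curve lie in a smooth variety defined over $k$ cannot be dropped.
\end{example}

\end{document}
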